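# Optimal Dynamic Range Reporting in External Memory in Four and More Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine the query complexity of dynamic orthogonal range reporting in external memory for every constant dimension $d\ge4$. We describe a deterministic data structure that uses $\frac NB\log^{O(1)}N$ blocks, supports insertions and deletions in $\log^{O(1)}N$ amortized I/Os, and reports the $k$ points in a query box in
$$O\left(\Big(\frac{\log N}{\log (B\log N)}\Big)^{\lfloor d/2\rfloor}+\Big(\frac{\log N}{\log\log N}\Big)^{\lfloor d/2\rfloor-1}+\frac kB\right)$$
I/Os, where $B\le\sqrt N$ is the block size. The query bounds of previous dynamic structures have $d-1$ logarithmic factors. Under the standard indivisibility assumption, we prove a matching lower bound for all block sizes above a constant.

## 1 Introduction

A dynamic data structure for orthogonal range reporting stores a changing set $S$ of at most $N$ points in $d$ dimensions and lists, on request, the $k$ points of $S$ inside an axis-parallel box. In this paper we find the optimal query cost for all $d\ge4$, when space is within a polylogarithmic factor of linear and updates have polylogarithmic cost.

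We work in the external memory model. One I/O transfers a block of $\Theta(B)$ words, a point occupies $O(1)$ words, and space is counted in blocks. We assume that $N$ is sufficiently large, that $B\le\sqrt N$, and that internal memory holds $\Omega(\min(B,\log N))$ blocks. If $B<\log N$, we also assume that coordinates are integers that fit in a word. Logarithms are binary. We write *polylog* for $\log^{O(1)}N$ and set
$$D=\lfloor d/2\rfloor,\qquad L=\frac{\log N}{\log\log N},\qquad Q=\Big(\frac{\log N}{\log(B\log N)}\Big)^{D}+L^{D-1}.$$
Constants hidden in upper bounds, including those in exponents, depend only on $d$.

In two dimensions, Arge, Samoladas, and Vitter [8] obtained a dynamic structure with query cost $O(\log_BN+\frac kB)$. In three dimensions this cost is achieved by static structures [1, 2], and Nekrich [17] gave a dynamic structure with query cost $O(\log_B^2N+\frac kB)$. Range trees of large degree [6] extend these results at the price of a factor $L$ per dimension. Nekrich asked whether any structure, static or dynamic, achieves $\log_B^{O(1)}N+O(\frac kB)$ I/Os for $d\ge4$.

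The published bounds in internal memory also grow by about one logarithmic factor per dimension [16, 18, 19]; see Table 1. The lower bound of Afshani, Arge, and Larsen [3, 4] for static pointer machine structures is $\Omega(\log N\cdot L^{D-2}+k)$. It grows by one such factor for every two dimensions.

| Model | Ref. | Query | Updates |
|---|---|---|---|
| RAM | [18] | $O(L^{d-3}+k)$ | no |
| Pointer machine | [19] | $O(\log^{d-3}N\log\log N+k)$ | no |
| RAM | [16] | $O(L^{d-1}+k)$ | yes |
| RAM | * | $O(L^{D}+k)$ | yes |
| I/O | [1]+[6] | $O(\log_BN\cdot L^{d-3}+\frac kB)$ | no |
| I/O | [8]+[6] | $O(\log_BN\cdot L^{d-2}+\frac kB)$ | yes |
| I/O | [17]+[6] | $O(\log_B^2N\cdot L^{d-3}+\frac kB)$ | yes |
| I/O | * | $\Theta(Q+\frac kB)$ | yes |

Table 1: Query bounds for $d\ge4$. All structures use $N\cdot$polylog words, and the dynamic ones have polylog update cost. An asterisk marks the results of this paper.

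We describe a fully dynamic structure with query cost $O(Q+\frac kB)$ (Theorem 1) and show that both terms of $Q$ are necessary when points are indivisible (Theorem 2). For $B\ge\log N$ we have $Q=\Theta(\log_B^DN+L^{D-1})$. The first term is forced by the update cost and the second by the space. Thus, for indivisible points and near-linear space, the answer to the question of [17] is negative. On the other hand, if $\log B\le\sqrt{\log N\log\log N}$, then the three-dimensional query bound of [17] also holds in four and five dimensions. For $B=1$ we obtain a word RAM structure that reduces the exponent of [16] from $d-1$ to $\lfloor d/2\rfloor$. The exponents in our space and update bounds are considerably larger than those of range trees.

In section 2 we show that a dominance query can be covered by a few small sets, called buckets, after a small fraction of the points is exported to another structure. A point in the query range may be missed, but only if many exported points also lie in the range. The main tool is a partition tree that removes two dimensions at the cost of one logarithmic factor. In section 3 we find the buckets with $O(1)$ I/Os each. In section 4 we make the structure dynamic. Exported points serve as witnesses that the answer is large, and a point is reinserted when too many of its witnesses are deleted. One set of exported points serves the whole recursion on dimensions, so the query pays for dynamization only once. Section 5 contains the construction algorithm and section 6 the lower bounds.

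Several ingredients come from earlier work. We use the logarithmic method [9], buffer trees [7], and a deletion buffer shared by several small structures [17]. Removing points that occur in too many lists, and reinserting a list after many deletions, are ideas of Chan [10]. Fact 2 is related to the observation of Engel et al. [12] that a weak antichain in $\mathbb Z^d$ splits into $d$ sets with injective projections. The search in section 3 is a form of fractional cascading [11]; related searches in shallow cuttings appear in [5, 19]. The hard instance of section 6 is that of [3], and the static half of Theorem 2 adapts their argument to blocks. The dynamic half combines this instance with epochs [13].

## 2 Covering a Dominance Query by Small Sets

**Overview.** In sections 2 and 3 we consider a static set $P$ of $n\le N$ points and an integer $h$ with $\log N\le h\le\lceil B\log N\rceil$. Every polylog factor is therefore $h^{O(1)}$. Let $\ell=O(\log_hN)$ be the smallest integer with $h^\ell>N$. We set
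$$K=B\lceil\log^{d+1}N\rceil,\qquad \Delta=h^c,\qquad T=\Delta^2K,$$
where $c$ is a sufficiently large integer depending on $d$. In these two sections, factors written as polylog do not depend on $c$.

We write $x\preceq y$ if $x_i\le y_i$ for all $i$, and $x\prec y$ if $x_i<y_i$ for all $i$. We replace coordinates by ranks, breaking ties consistently, so that on each axis the points have distinct coordinates in $\{0,\dots,n-1\}$. A *dominance query* is a point $q\in\{0,\dots,n\}^d$, and it asks for all $p\prec q$. The ranks of a query are never computed: a comparison with a stored rank is carried out on the corresponding original coordinate.

The *shape* of a box is its vector of side lengths. A *dyadic box* is a product of intervals $[a2^s,(a+1)2^s)$ with integers $a,s\ge0$ and $2^s\le2N$. There are polylog dyadic shapes, and dyadic boxes of one shape are disjoint. Every box $\prod_i[0,q_i)$ is a disjoint union of polylog dyadic boxes.

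A *cover* of $P$ consists of:

- a set $E\subseteq P$ of *exported* points;
- *buckets*, which are subsets of $P$ with at most $T$ points;
- *guards*, which are subsets $G\subseteq P$ with a *threshold* $\tau_G\ge K$ such that $|G|\le h^{O(1)}\tau_G$;
- for every query $q$, a family $\mathcal B(q)$ of pairwise disjoint buckets.

We require the following property.

> $(*)$ Every $p\in P\setminus E$ with $p\prec q$ belongs to a bucket of $\mathcal B(q)$, or to a guard $G$ that contains at least $3\tau_G$ points $e\in E$ with $e\prec q$.

In this section we obtain $(*)$ with $4\tau_G$ in place of $3\tau_G$. The slack is used in section 3.

The cover is defined recursively. A *task* is a pair $(I,X)$, where $I\subseteq\{1,\dots,d\}$ is the set of *free* coordinates and $X\subseteq P$. Inside a task, points, boxes, and the relations $\prec$ and $\preceq$ refer to the free coordinates only. The first task is $(\{1,\dots,d\},P)$. Exporting a point marks it as a member of $E$ and does not remove it from other tasks.

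If $|I|\le1$, we sort $X$ by the free coordinate, or arbitrarily if there is none. We cut it into runs of $T$ points, where the last run may be shorter. Each run is a guard with threshold $K$, and we export its first $4K$ points, or all of them if there are fewer. If a non-exported point of the run satisfies $p\prec q$, then so do its first $4K$ points. At most $4K+4|X|/\Delta^2$ points are exported.

A task with $|I|\ge2$ is processed in two stages.

**Flattening.** A point in a dyadic box is *low* if it lies in the lower half in every coordinate, and *high* if it lies in the upper half in every coordinate. We examine all dyadic boxes in turn. As long as the current box contains $4K$ low points and $\Delta K$ high points among the remaining points of $X$, we remove that many of each kind. The removed points form a guard with threshold $K$, and the low ones are exported. If a high point of this guard satisfies $p\prec q$, then so do all its low points. At most $4|X|/\Delta$ points are exported. Let $A$ be the set that remains.

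**Fact 1** *There is no point $z$ such that $T$ points $p\in A$ satisfy $p\prec z$ and $T$ points $p'\in A$ satisfy $z\preceq p'$.*

*Proof*: Suppose that there are two such sets of $T$ points. For each of the $T^2$ pairs $(p,p')$, the point $p$ is low and $p'$ is high in the smallest dyadic box containing both. Let a box have $a$ low points from the first set and $b$ high points from the second. Then $\min(a,b)\le\Delta K$, so $ab\le\Delta K(a+b)$. The boxes of one shape thus account for at most $2T\Delta K$ pairs. Hence $T\le\Delta K\cdot\text{polylog}$, which is false for large $c$. $\square$

**Partition Tree.** Let $f(z)=1$ if at least $T$ points $p\in A$ satisfy $p\prec z$, and let $f(z)=0$ otherwise. The function $f$ is monotone. Every node of the partition tree has a *cell* $\prod_{i\in I}[a_i,b_i)$, and the cell of the root is $[0,h^\ell)^I$. A node is a leaf if its cell contains fewer than $T$ points of $A$. These points form a bucket.

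For any other node we have $f(b)=1$, and $f(a)=0$ by Fact 1. We walk from the corner $a$ to the corner $b$, replacing $a_i$ by $b_i$ in increasing order of $i$. Exactly one edge of this walk changes $f$ from 0 to 1. If this edge has direction $i$, we *cut* the node in direction $i$: the interval $[a_i,b_i)$ is split into $h$ equal parts, which give the cells of the children. This is possible because side lengths are powers of $h$ and the cell contains points with distinct $i$-th coordinates. The tree has height at most $d\ell$ and $O(h\ell|X|/T)$ non-root nodes.

A point $p\in A$ is *relevant* for a node $v$ with cell $\prod[a_i,b_i)$ if $p\prec b$. In this case let
$$\mathrm{out}(p,v)=\{i\in I: p_i<a_i\}.$$
This set is empty at the root. When we move to a child for which $p$ is still relevant, the set either stays the same or gains the direction of the cut. We define two kinds of sets $X_{v,J}$.

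1. For a node $v$ with parent $u$ and for $|J|=2$, it consists of the points relevant for $v$ with $\mathrm{out}(p,v)=J$ and $|\mathrm{out}(p,u)|=1$.
2. For a leaf $v$ and for $|J|=1$, it consists of the points relevant for $v$ with $\mathrm{out}(p,v)=J$.

Every non-empty $X_{v,J}$ gives a subtask $(I\setminus J,X_{v,J})$, which is attached to $v$.

**Search Procedure.** Given $q$, we follow the path to the leaf whose cell contains $q$. We take the bucket of that leaf and recursively visit all subtasks attached to the path. The buckets collected in this way form $\mathcal B(q)$.

A point $p\in A$ with $p\prec q$ is relevant for every node on the path. Either $|\mathrm{out}(p,v)|$ reaches 2 at some node, or it is at most 1 at the leaf. Hence $p$ belongs to a visited subtask or to the bucket of the leaf. These sets are pairwise disjoint. Moreover, every point $p'$ of a visited set $X_{v,J}$ satisfies $p'_i<a_i\le q_i$ for $i\in J$, so the subtask may ignore these coordinates. Property $(*)$, with $4\tau_G$, follows by induction on $|I|$.

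A task with at most one free coordinate contributes no bucket. Hence a task with two free coordinates contributes one bucket, and a task with three contributes at most four. A task with $m\ge4$ free coordinates visits $O(\ell)$ subtasks with $m-2$ free coordinates and at most $m$ subtasks with $m-1$. By induction it contributes $O(\ell^{\lfloor m/2\rfloor-1})$ buckets.

**Space Usage.** A point with $\mathrm{out}(p,u)=\{i\}$ is passed to all $h$ children when $u$ is cut in direction $i$. We must show that this rarely happens. Consider a node $u$ with a proper ancestor that is cut in direction $i$, and let $w$ be the lowest such ancestor. The *$i$-label* of $u$ consists of $i$, the shapes of the cells of $w$ and $u$, and the projection of the cell of $u$ along direction $i$.

**Fact 2** *At most $h$ nodes of a partition tree have the same label. For every point $p$ there is a set of polylog labels, depending only on $p$ and $I$, that contains the $i$-label of each node $u$ with $\mathrm{out}(p,u)=\{i\}$.*

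*Proof*: A label determines the shape of the cell of $w$ and its projection along direction $i$. Suppose that two different nodes with this shape and this projection are both cut in direction $i$. Their cells differ only in the $i$-th interval. Their walks therefore use edges of direction $i$ that lie on a common line and have disjoint interiors. The function $f$ changes from 0 to 1 on both edges, which contradicts monotonicity.

So the label determines $w$. The $i$-th interval of $u$ is one of the $h$ parts of the $i$-th interval of $w$, and the other intervals are given by the label. This proves the first claim.

If $\mathrm{out}(p,u)=\{i\}$, then the projection of the cell of $u$ contains the projection of $p$. The label is then determined by $p$, $i$, and two shapes, and there are at most $(\ell+1)^d$ shapes. $\square$

We give every subtask a *signature*. For a set $X_{v,J}$ of the first kind we have $J=\{i,j\}$, where the parent $u$ is cut in direction $j$. Its signature is $J$ together with the $i$-label of $u$. For a set $X_{v,\{i\}}$ of the second kind, the signature is $\{i\}$ together with the $i$-label of $v$. By Fact 2, at most $h^2$ subtasks of one task share a signature.

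The *history* of a task is the sequence of signatures that leads to it from the first task. Histories have length at most $d$, so at most $h^{2d}$ tasks share a history. By the second part of Fact 2, the tasks containing a given point have only polylog different histories. Each point therefore occurs in at most $h^{2d}\cdot$polylog tasks.

Two buckets are in the same *class* if they have the same cell and their tasks have the same history. A class has at most $h^{2d}$ buckets. The buckets containing a given point belong to only polylog classes, however large $h$ is. This will make deletions cheap when $h$ is polynomial in $B$.

Finally, we count exported points. We charge the additive term $4K$ of a task with $|I|\le1$ to its parent. A task $(I,X)$ has $O(h\ell|X|/T)$ subtasks, so it is responsible for at most $h|X|\cdot\text{polylog}/\Delta$ exported points. Summing over all tasks, we obtain for large $c$
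$$|E|\le h^{2d+1}n\cdot\text{polylog}/\Delta\le n/(2h).\tag{1}$$

## 3 Finding the Buckets

A predecessor search among $h^{O(1)}$ keys takes $O(1)$ I/Os. We use a B-tree if $B\ge\log N$. Otherwise there are only polylog keys, and we use a fusion tree [14]. So in $O(1)$ I/Os we can move to a child in a partition tree. We can also locate $q$ in a grid with $h^{O(1)}$ boxes and read a table entry for its box.

Walking down a partition tree costs $O(\ell)$ I/Os. We can afford this in tasks with at least four free coordinates. A *border task* is a task with two or three free coordinates whose parent has at least four. We now modify the cover so that a visited border task, including its descendants, costs $O(1)$ I/Os.

Let $|I|\in\{2,3\}$. A point $z\in\{0,\dots,n\}^I$ *avoids* a set $R$ if no $y\in R$ satisfies $y\preceq z$. Let $\mathrm{Max}(R)$ be the set of maximal points that avoid $R$. We use the well-known bound
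$$|\mathrm{Max}(R)|\le2|R|+1.$$
Indeed, in the plane, adding a point to $R$ creates at most two new maximal points. In three dimensions we sweep along the last coordinate. The points of $\mathrm{Max}(R)$ have distinct projections, and each projection is maximal in the plane at some time of the sweep. This also computes $\mathrm{Max}(R)$ in $(|R|+1)\cdot$polylog time.

**Pruning.** Before processing a border task $(I,X)$, we set $Y_\ell=X$ and $R_\ell=\emptyset$. Then we perform the following steps for $r=\ell-1,\dots,0$.

1. For every $z\in\mathrm{Max}(R_{r+1})$, form the list $C_z=\{p\in Y_{r+1}:p\prec z\}$. Export the points that occur in more than $\Delta$ of these lists. Let $Y_r$ consist of all other points of $Y_{r+1}$.
2. Make every $C_z\cap Y_r$ a guard with threshold $Kh^r$.
3. Call a dyadic box *$r$-heavy* if it contains at least $Th^r$ points of $Y_r$. In each $r$-heavy box, export $4Kh^r$ points of $Y_r$, without removing them from $Y_r$. Let $R_r$ consist of $R_{r+1}$ and the upper corners of the $r$-heavy boxes.

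The task is then processed as in section 2, with $Y_0$ in place of $X$.

**Fact 3** *Pruning has the following properties.*

*(a) $|R_r|\le\text{polylog}\cdot|X|/(Th^r)$.*

*(b) If $z$ avoids $R_r$, then at most $Th^r\cdot\text{polylog}$ points $p\in Y_r$ satisfy $p\prec z$.*

*(c) If $z$ avoids $R_{r+1}$, then at most $h\cdot\text{polylog}$ points $y\in R_r$ satisfy $y\preceq z$.*

*(d) If $q$ does not avoid $R_0$, then some guard $G$ contains all non-exported $p\in X$ with $p\prec q$, as well as $4\tau_G$ exported points $e\prec q$.*

*Proof*: (a) There are at most $|X|/(Th^s)$ $s$-heavy boxes of one shape. Sum over all shapes and all $s\ge r$.

(b) For $r=\ell$ this is trivial. Otherwise, $\prod[0,z_i)$ is a union of polylog dyadic boxes whose upper corners are $\preceq z$. None of them is $r$-heavy.

(c) Each such $y$ is the upper corner of an $r$-heavy box inside $\prod[0,z_i)$. By (b), this region contains at most $Th^{r+1}\cdot$polylog points of $Y_{r+1}\supseteq Y_r$. So there are at most $h\cdot$polylog such boxes of each shape.

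(d) Let $r<\ell$ be the largest index such that $q$ does not avoid $R_r$. Then $q\preceq z$ for some $z\in\mathrm{Max}(R_{r+1})$, and some $r$-heavy box lies inside $\prod[0,q_i)$. The guard $C_z\cap Y_r$ contains the $4Kh^r$ points exported from this box. It also contains every non-exported $p\in X$ with $p\prec q$. $\square$

By (b), the new guards have size at most $h^{O(1)}$ times their thresholds. By (a) and (b), the lists formed in one round have total size $|X|\cdot$polylog; if $R_{r+1}$ is empty, there is just one list. Hence step 1 exports $|X|\cdot\text{polylog}/\Delta$ points over all rounds. The same bound holds for step 3, so (1) remains valid. Pruning a task puts each point into at most $\ell\Delta$ guards.

**Tables for a Border Task.** If $q$ does not avoid $R_0$, we skip the task. Property $(*)$ holds for its points by Fact 3(d).

Otherwise $q\preceq z$ for some $z\in\mathrm{Max}(R_0)$. By Fact 3(b), only $Bh^{O(1)}$ points $p\in Y_0$ satisfy $p\prec z$. For each $z\in\mathrm{Max}(R_0)$ we divide $\{x:x\preceq z\}$ by a grid with $h^{O(1)}$ boxes, so that every slab contains at most $B$ of these points. For the largest point $q'$ of each grid box we store the at most four buckets that the task returns for $q'$.

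We use these buckets for every $q$ in the grid box. Every $p\prec q$ satisfies $p\prec q'$, and at most $3B\le K$ points of $Y_0$ are $\prec q'$ but not $\prec q$. A guard with $4\tau_G$ exported points $\prec q'$ therefore has at least $3\tau_G$ exported points $\prec q$. No descendant of a border task is a border task, so this loss occurs only once, and $(*)$ holds.

**Search Procedure.** It remains to find such a point $z$, or to learn that none exists, for all border tasks on a path. Fix a task with four or five free coordinates and a subset $I'$ of two or three of them. Each node $v$ of its partition tree has at most one subtask with free set $I'$. Let $R_{v,r}$ be the set $R_r$ of that subtask. We set $R_{v,r}=\emptyset$ if there is no such subtask or if $r\ge\ell$. All points below are restricted to the coordinates in $I'$.

We attach a chain of $\ell$ dummy nodes below every leaf. If $v$ is an ancestor of $w$ at distance $r\ge0$, let $F_w(v)=R_{v,r}$. Let $U_w(q)$ be the union of those sets $F_w(v)$ that $q$ avoids. A *finger* for $q$ at $w$ is a point $z\in\mathrm{Max}(U_w(q))$ with $q\preceq z$. Note that a finger avoids $F_w(v)$ if and only if $q$ does.

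There can be exponentially many different unions $U_w(q)$, but there are few fingers. Each coordinate of a finger either equals $n$ or is prevented from increasing by a point of a single set $F_w(v)$. So every finger belongs to
$$\Phi_w=\bigcup_{|V|\le3}\mathrm{Max}\Big(\bigcup_{v\in V}F_w(v)\Big),$$
where $V$ ranges over sets of ancestors of $w$. We have $|\Phi_w|\le\text{polylog}\cdot(1+\sum_v|F_w(v)|)$. A node has at most $h^r$ descendants at distance $r$. Hence, if $X_v$ is the point set of the subtask at $v$, Fact 3(a) gives
$$\sum_w\sum_v|F_w(v)|\le\sum_v\sum_{r<\ell}h^r|R_{v,r}|\le\text{polylog}\cdot\sum_v|X_v|/T.\tag{2}$$

Next we show how to move a finger from $w$ to its parent $w'$. Fix $z\in\Phi_w$. Let $V_z$ be the set of ancestors $v$ of $w'$ such that $z$ avoids $F_w(v)$. Consider the points $y\preceq z$ that belong to $F_{w'}(v)$ for some $v\in V_z$. By Fact 3(c), there are $h^{O(1)}$ of them. Their coordinates divide $\{x:x\preceq z\}$ into $h^{O(1)}$ grid boxes, and within one box all comparisons $y_i\le x_i$ have fixed outcomes.

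For the largest point $q'$ of each box, let $V'$ consist of those $v\in V_z$ for which $q'$ avoids $F_{w'}(v)$. We store with the box a pointer to some $z'\in\mathrm{Max}(\bigcup_{v\in V'}F_{w'}(v))$ with $q'\preceq z'$. As above, $z'\in\Phi_{w'}$.

Suppose that $z$ is a finger for $q$ and that $q$ lies in this box. If $v\notin V_z$, then $q$ does not avoid $F_w(v)$, and hence it does not avoid the larger set $F_{w'}(v)$. If $v\in V_z$, then $q$ avoids $F_{w'}(v)$ exactly when $q'$ does. Thus $z'$ is a finger for $q$ at $w'$.

Finally, every $z\in\Phi_w$ that avoids $F_w(w)=R_{w,0}$ stores a pointer to some $z^*\in\mathrm{Max}(R_{w,0})$ with $z\preceq z^*$.

A query first walks down to its leaf and to the end of the dummy chain. There all sets $F_w(v)$ are empty, so $(n,\dots,n)$ is a finger. The query then moves the finger up to the root. At each node with a border task, it either skips the task or follows the pointer to $z^*$ and reads the buckets from the table of $z^*$. This takes $O(\ell)$ I/Os for each of the $O(1)$ sets $I'$.

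A task with four or five free coordinates therefore spends $O(\ell)$ I/Os on its tree and its border tasks. By the induction of section 2, a task with $m\ge4$ free coordinates costs $O(\ell^{\lfloor m/2\rfloor-1})$ I/Os. Together with the construction algorithm of section 5, this gives the following result.

**Lemma 1** *A set $P$ of $n$ points has a cover with these properties.*

1. *At most $n/(2h)$ points are exported.*
2. *Every point belongs to $h^{O(1)}$ buckets and guards.*
3. *The buckets are divided into classes of size $h^{O(1)}$, and the buckets containing any one point belong to polylog classes.*
4. *The family $\mathcal B(q)$ has $O(\log_h^{D-1}N)$ buckets, whose addresses can be found in $O(\log_h^{D-1}N)$ I/Os.*

*The cover and its search structures use $h^{O(1)}(1+n/B)$ blocks and can be constructed in $h^{O(1)}(1+n/B)$ I/Os.*

## 4 Dynamic Range Reporting in $d$ Dimensions

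We first support dominance queries. Points have unique identifiers. A point that the user deletes and inserts again counts as a new point.

**Data Structure.** Let $H=\lceil B^\varepsilon\log N\rceil$, where the constant $\varepsilon\in(0,1)$ is fixed below. Let $n_0=\max(|S|,B)$, and define
$$h_j=\min\big(H,\ \lceil(n_0/n_j)^\varepsilon\log N\rceil\big),\qquad n_{j+1}=\max(B,\ n_j/h_j).$$
Let $g$ be the first index with $n_g=B$. After every $\lceil n_0/2\rceil$ updates we recompute these parameters and rebuild all levels.

There are levels $0,\dots,g$. Level $g$ is a plain list. Level $j<g$ stores the cover of Lemma 1, with parameter $h_j$, for a set $P_j$. Its exported set is $E_j$. When the level is built, the points of $P_j\setminus E_j$ become *live* in it, and exported points are dropped from its buckets. All points of the list are live in level $g$.

To *rebuild from level $j$*, we let $P_j$ be the set of live points of levels $j,\dots,g$. We build level $j$, set $P_{j+1}=E_j$, and continue down to the list. A new point is appended to the list. When $n_{j+1}$ points have been appended since level $j$ was built, we rebuild from level $j$, choosing the smallest such $j$. Since $|E_j|\le|P_j|/(2h_j)$, induction shows that $|P_j|\le2n_j$ and that the list has $O(B)$ points.

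Each bucket of level $j$ is stored as follows. We cut every axis into slabs of at most $B$ points of the bucket, which gives a grid with $h_j^{O(1)}$ boxes. For each grid box we store the answer for its largest point. This list contains the answer for any query in the box, and at most $dB$ other points. So a bucket reports $k'$ points in $O(1+k'/B)$ I/Os, and it can be rebuilt in $h_j^{O(1)}$ I/Os.

We also keep $S$ in a *slow structure*: a dynamic range tree [20] with B-trees on the last coordinate. It has query cost $O(\log^dN+\frac kB)$, polylog amortized update cost, and polylog space overhead.

Between operations we maintain three invariants.

- **(I1)** Every point of $S$ is live in exactly one level.
- **(I2)** A point of $P_j\cap S$ that is not live in level $j$ is live in a level with a larger index.
- **(I3)** If a guard $G$ of level $j$ contains a point that is live in level $j$, then fewer than $2\tau_G$ points of $G$ have been deleted.

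**Deletions.** We call buckets and guards *containers*. The *record* of a point in level $j$ lists its $h_j^{O(1)}$ containers and its polylog classes. Records can be looked up in a B-tree. Every guard also stores copies of the records of its points.

When $p$ is deleted, it ceases to be live, and we remove it from the list if it is there. In every level $j$ with $p\in P_j$, we send a *delete message* to every container of $p$.

A guard $G$ *fires*, once, when it has received $\tau_G$ delete messages. All points of $G$ that are live in its level then cease to be live, and we send a *move message* to each of their containers in that level. Guards are fired one at a time. When no guard is left to fire, the moved points are appended to the list like new points. Move messages do not count towards thresholds. Each level also keeps a log of its deleted and moved points, so that its live points can be found by sorting when it is rebuilt.

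We cannot afford one I/O per message. Each level therefore has a balanced binary tree whose leaves are its containers, with a buffer in every node. Let $b=\max(1,\lfloor B/\log N\rfloor)$. Messages enter at the root. A buffer with at least $b$ messages is emptied into its children or, at a leaf, delivered to the container. A bucket that receives messages is rebuilt without the corresponding points. A guard stores the messages it receives.

A message costs $H^{O(1)}/B$ amortized I/Os, including its share of rebuilding a bucket. At most $(b-1)\cdot O(\log N)=O(B)$ messages to any one container are undelivered, and they can be fetched in $O(\log N)$ I/Os. A firing guard first fetches its undelivered messages, so it knows exactly which of its points are live.

No point is therefore moved twice out of the same level, which gives (I1). Moved points enter level $g$, exported points enter later levels, and a point can return to a level with index at most $j$ only when level $j$ is rebuilt. This gives (I2). A guard with a live point has not fired. It has received fewer than $\tau_G$ delete messages, and only $O(B)\le\tau_G$ more are on their way. This gives (I3).

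A bucket may still store $O(B)$ points that are no longer live, and deleted points must not be reported. For this purpose every class has one *deletion buffer* with room for $B$ points. A deleted point is written at once into the buffers of all its classes, which takes polylog I/Os. When a deletion buffer is full, every bucket of the class fetches its messages and is rebuilt, and the buffer is cleared. This costs $H^{O(1)}/B$ I/Os per entry. Thus a deleted point that is still stored in a bucket is always in the deletion buffer of its class.

**Search Procedure.** We scan the list. In each level we query the buckets of $\mathcal B(q)$ and discard the points found in their deletion buffers. The points $p\prec q$ obtained in this way are the *candidates*. All of them belong to $S$, but a moved point may occur more than once. If there are at least $K$ candidates, counted with repetitions, we answer the query with the slow structure. Otherwise we remove repetitions and report the candidates.

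**Fact 4** *If there are fewer than $K$ candidates, then every $p\in S$ with $p\prec q$ is a candidate.*

*Proof*: Suppose not. Among the missed points, choose $p$ that is live in the level with the largest index $j$. Then $j<g$, and $p$ is in no bucket of $\mathcal B(q)$ in level $j$. By $(*)$, it belongs to a guard $G$ that contains at least $3\tau_G$ exported points $e\prec q$. By (I3), at least $\tau_G\ge K$ of these are still in $S$. By (I2), they are live in levels with indices above $j$. By the choice of $p$ they are all candidates, a contradiction. $\square$

We now bound the query cost. As long as $h_j<H$, the quantity $y_j=(n_0/n_j)^\varepsilon\log N$ satisfies $y_{j+1}\ge y_j^{1+\varepsilon}$, except possibly at the last level. So these levels have $\log h_j\ge(1+\varepsilon)^j\log\log N$. There are $O(\log_HN)$ levels with $h_j=H$. Hence
$$\sum_{j<g}\log_{h_j}^{D-1}N\ \le\ L^{D-1}\sum_{j\ge0}(1+\varepsilon)^{-j(D-1)}+O(\log_H^DN)\ =\ O(Q),$$
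where we used $D\ge2$. So we visit $O(Q)$ buckets and find them in $O(Q)$ I/Os.

The buckets visited in one level are disjoint, and each point is live in one level. We therefore retrieve at most $k+O(BQ)$ points, in $O(Q+\frac kB)$ I/Os. The term $O(BQ)$ is at most $K/2$. So the slow structure is used only when $k\ge K/2$, and then it costs $O(\frac kB)$.

Otherwise the candidates occupy polylog blocks. If $B\ge\log N$, we remove repetitions by merge sort with fan-in $\Omega(\log N)$, which takes $O(1)$ passes. If $B<\log N$, then $b=1$, so messages are delivered at once and there are no repetitions.

**Space Usage and Updates.** Rebuilding from level $j$ costs $H^{O(1)}n_j/B$ I/Os. It is charged to the $n_{j+1}\ge n_j/H$ points appended since that level was built. There are $O(\log N)$ levels, and moved points are appended a block at a time. Hence appending a point costs $H^{O(1)}/B$ amortized I/Os. The periodic rebuilding of all levels adds $H^{O(1)}/B$ I/Os per update.

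A firing guard $G$ moves $H^{O(1)}\tau_G$ points and sends $H^{O(1)}\tau_G$ messages. The total cost is $H^{O(1)}\tau_G/B$, and we charge it to the $\tau_G$ delete messages that the guard received. One deletion sends $H^{O(1)}$ delete messages.

Thus an update costs $\text{polylog}+H^a/B$ amortized I/Os, and level $j$ uses at most $h_j^an_j/B$ blocks. Here the constant $a\ge2$ depends on $d$ but not on $\varepsilon$. We set $\varepsilon=1/a$. Then $H^a/B$ is polylog, and $h_j^an_j\le(2\log N)^an_0$.

**Lemma 2** *Dominance queries on a dynamic set $S$ of at most $N$ points can be answered in $O(Q+\frac kB)$ I/Os, with $(1+|S|/B)\cdot\text{polylog}$ blocks of space and polylog amortized update cost.*

**General Queries.** We apply the standard reduction from two-sided to one-sided constraints, also used in [17], to each coordinate in turn. We keep a weight-balanced binary tree on the coordinate, with $\Theta(B)$ points per leaf. Each node has secondary structures for its points, one for each orientation of a one-sided constraint. A query interval is split at the highest node whose separator it contains, which gives one-sided queries to the two children. If there is no such node, we scan one leaf.

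A box thus becomes at most $2^d$ dominance queries on disjoint sets. With partial rebuilding, space and amortized update cost grow by polylog factors.

The splitting node must be found in $O(Q)$ I/Os. If $B<\log N$, then $Q=\Omega(\log N)$, and we walk down the tree. Otherwise each node stores, in $O(1)$ blocks, a copy of the top $\lfloor\log\log N\rfloor$ levels of its subtree, and the search takes $O(L)$ I/Os. These copies are maintained at polylog amortized cost. This proves our main result.

**Theorem 1** *For every constant $d\ge4$ there is a deterministic data structure that answers $d$-dimensional orthogonal range reporting queries in*
$$O\left(\Big(\frac{\log N}{\log (B\log N)}\Big)^{\lfloor d/2\rfloor}+\Big(\frac{\log N}{\log\log N}\Big)^{\lfloor d/2\rfloor-1}+\frac kB\right)$$
*I/Os in the worst case. It uses $(1+|S|/B)\log^{O(1)}N$ blocks and supports insertions and deletions in $\log^{O(1)}N$ amortized I/Os.*

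For $B=1$ the query algorithm performs $O(1)$ word operations per I/O. We obtain a word RAM structure with query time $O((\log N/\log\log N)^{\lfloor d/2\rfloor}+k)$, space $N\cdot$polylog, and polylog amortized update time.

## 5 Construction of a Cover

We prove the space and construction bounds of Lemma 1. Let $W$ stand for any quantity of the form $h^{O(1)}(1+n/B)$.

The point sets of all tasks have total size $h^{O(1)}n$. A task $(I,X)$ has $O(h\ell|X|/T)$ non-root nodes, subtasks are attached only to such nodes, and $T\ge B$. So there are $W$ tasks, nodes, and buckets. By Fact 3(a) and (2), there are also $W$ guards, heavy boxes, elements of the sets $\mathrm{Max}(R_r)$ and $\Phi_w$, and table entries. We may therefore spend $h^{O(1)}$ I/Os on each of these objects. We may also sort each point set $h^{O(1)}$ times.

We need one auxiliary structure. Given $m$ points, we store for every dyadic shape a copy of the points, sorted by the box that contains them. This takes $(1+m/B)\cdot$polylog I/Os. By binary search in these copies, we can count the points $\prec z$ in polylog I/Os and list them in $\text{polylog}+O(k/B)$ I/Os.

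*Flattening* handles one shape at a time. We sort the remaining points by box, separate the low and high points of each box, and form the guards by scanning.

The *partition tree* is built from the root down. The direction of a cut is found with $O(1)$ counting queries on $A$. Each node $v$ receives the list of its relevant points with $|\mathrm{out}(p,v)|\le1$. Scanning this list $O(h)$ times produces the lists of the children and the sets $X_{v,J}$. A point has an empty set $\mathrm{out}(p,v)$ at $O(\ell)$ nodes, and a one-element set at $h\cdot$polylog nodes by Fact 2. So the lists have total size $h^{O(1)}|X|$.

In *pruning*, we compute $\mathrm{Max}(R_{r+1})$ by the sweep of section 3, spending one I/O per operation. The lists $C_z$ come from reporting queries. The points that occur in too many lists, and the heavy boxes, are found by sorting. The grid of a point of $\mathrm{Max}(R_0)$ needs one reporting query and $O(1)$ sorts. Each of its entries is filled by running the search procedure of section 2.

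For the *fingers*, we compute $\Phi_w$ by one sweep for each set of at most three ancestors. The grid of $z\in\Phi_w$ is obtained by reporting queries on the sets $R_{v,r}$. To extend $q'$ to a maximal point $z'$, we increase its coordinates one after another, using binary search and counting queries on these sets. We then look up $z'$ in $\Phi_{w'}$.

Finally, classes and the records of section 4 are computed and copied into the guards by sorting. The total cost is $W$ I/Os. This also bounds the space, including the working space, and completes the proof of Lemma 1.

## 6 Lower Bounds

We use the indivisibility assumption of the indexability model [15, 21]. A block holds at most $B$ points, and a point can be written into a block only after it has been inserted. A query starts with empty internal memory. For every point that it reports, it must read a block holding that point. All other information, including the addresses of blocks, is free.

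Consider a deterministic structure that answers dominance queries on at most $N$ points in $t+\gamma k/B$ I/Os. Here $\gamma\ge1$ is a constant and $B\ge2\gamma$. A query with $k=1$ shows that $t\ge1/2$. Let $\alpha$ be any positive constant.

**Hard Instances.** We represent a box $\prod_{i=1}^D[a_i,b_i)$ by the point $(a_1,-b_1,\dots,a_D,-b_D)$. We represent $x\in[0,1)^D$ by the query $(x_1,-x_1,\dots,x_D,-x_D)$. For odd $d$ we add a dummy coordinate. If $x$ is on no boundary, the query reports exactly the boxes that contain $x$.

Fix integers $\beta\ge2$ and $m$. For $\sigma\in\{0,\dots,m\}^D$ let $|\sigma|=\sum_i\sigma_i$. The *boxes of type $\sigma$* are the $\beta^{|\sigma|}$ cells of the grid in $[0,1)^D$ with side lengths $\beta^{-\sigma_i}$. Let $x$ be the center of a uniformly random cell of type $(m,\dots,m)$. It lies in one box of each type. Small perturbations do not affect these queries, so a box can be represented by many distinct points.

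Two different boxes $O$ and $O'$ whose types satisfy $|\sigma|\le|\sigma'|$ have
$$\Pr[x\in O\cap O']\le\beta^{-|\sigma|-1}.\tag{3}$$
Indeed, they are disjoint if $\sigma=\sigma'$. Otherwise $\sigma'_i>\sigma_i$ for some $i$, so the intersection is at most a $1/\beta$ fraction of $O$.

**Bounded Update Cost.** Suppose that any $s$ updates, starting from the empty set, write at most $s\log^\alpha N$ blocks. Let $\beta=\lceil B^2\log^{\alpha+D+3}N\rceil$, and let $m$ be the largest integer with $m^D\beta^{Dm}\le N$. Then $m\le\log N$ and $m+1=\Theta(\log N/\log(B\log N))$. Since $t\ge1/2$, we may assume $m\ge1$.

We use all types in $\{1,\dots,m\}^D$. *Epoch* $e$ consists of the at most $m^D\beta^e$ boxes with $|\sigma|=e$. The sequence $\Sigma_0$ has no updates and consists of a single *checkpoint*. The sequence $\Sigma_e$ inserts a fresh point for every box of epoch $e$, performs $\Sigma_{e-1}$ $\beta$ times, and deletes these points.

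We perform $\Sigma_{Dm}$. It contains $\beta^{Dm-e}$ disjoint runs of $\Sigma_e$ and at most $2Dm^{D+1}\beta^{Dm}$ updates. The set never has more than $N$ points, and at a checkpoint it has one point for every box.

Choose a checkpoint uniformly at random, independently of $x$. It lies in a uniformly random run of $\Sigma_e$. The number $W_e$ of blocks written during this run satisfies
$$\mathbb E[W_e]\le2Dm^{D+1}\beta^e\log^\alpha N.$$
Call two boxes *linked* if some block holds their current points at the checkpoint. A block that holds a current point of epoch $e$ was written during the current run of $\Sigma_e$. So at most $B^2W_e$ linked pairs have $e$ as their smaller epoch. By (3), the expected number of linked pairs among the boxes containing $x$ is at most
$$\sum_{e=1}^{Dm}B^2\,\mathbb E[W_e]\,\beta^{-e-1}\le\frac{2D^2m^{D+2}B^2\log^\alpha N}{\beta}<1.$$
Hence, at some checkpoint, some query has $k=m^D$ answers, no two of which share a block. It follows that $t+\gamma m^D/B\ge m^D$, so $t\ge m^D/2$.

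**Bounded Space.** Suppose instead that $n\le N$ points are stored in at most $(1+n/B)\log^\alpha N$ blocks. We choose new values of $\beta$ and $m$ below, and use the $s=\binom{m+D-1}{D-1}$ types with $|\sigma|=m$. Each box is represented by $b=\lfloor B/(2\gamma)\rfloor\ge B/(4\gamma)$ points. There are $n=sb\beta^m$ points and at most $2s\beta^m\log^\alpha N$ blocks.

A block *owns* a box if it holds at least $b/s$ of the points of that box. A block owns at most $4\gamma s$ boxes. By (3), the probability that two boxes containing $x$ have a common owner is at most $32\gamma^2s^3\log^\alpha N/\beta$.

Let $\beta$ be a sufficiently large constant power of $\lceil\log N\rceil$, and let $m$ be maximal subject to $n\le N$. Then this probability is less than 1. Also $m=\Theta(L)$, because $B\le\sqrt N$.

Fix $x$ for which there is no common owner. If its query read fewer than $s$ blocks, each of the $s$ boxes containing $x$ would be owned by one of these blocks. Two of the boxes would then share an owner. Hence $t+\gamma sb/B\ge s$, and so $t\ge s/2=\Omega(L^{D-1})$.

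**Theorem 2** *Let $d\ge4$ and $\gamma\ge1$ be constants, and let $2\gamma\le B\le\sqrt N$. Suppose that a deterministic data structure with indivisible points answers $d$-dimensional dominance reporting queries in $t+\gamma k/B$ I/Os.*

1. *If its amortized update cost is polylog, then $t=\Omega\big((\log N/\log(B\log N))^{\lfloor d/2\rfloor}\big)$, regardless of space.*
2. *If it uses $(1+|S|/B)\cdot\text{polylog}$ blocks, then $t=\Omega\big((\log N/\log\log N)^{\lfloor d/2\rfloor-1}\big)$, even if it is static.*

*If both conditions hold, then $t=\Omega(Q)$, which matches Theorem 1.*

## 6 Conclusion

For $d\ge4$ and $\log N\le B\le\sqrt N$, dynamic orthogonal range reporting with indivisible points, polylogarithmic update cost, and polylogarithmic space overhead has query complexity
$$\Theta\Big(\log_B^{\lfloor d/2\rfloor}N+(\log N/\log\log N)^{\lfloor d/2\rfloor-1}+\tfrac kB\Big).$$
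Taking $B=\lfloor\sqrt N\rfloor$ shows that the bound $\log_B^{O(1)}N+O(\frac kB)$ cannot be achieved in this setting beyond three dimensions. When the second term dominates, our dynamic structure is asymptotically as fast as the best possible static one.

We have not optimized the exponents in the space and update bounds, and our update bound is amortized. It remains open whether the same query cost can be combined with the space and update cost of range trees. Our lower bounds depend on indivisibility, so they do not show that the word RAM bound is optimal.
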